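\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Obs}{\mathcal{O}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{Ultrametricity in the Edwards-Anderson model\\ with a rough free surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Parisi ultrametricity for the nearest-neighbor Edwards-Anderson model on a half-space of $\Z^d$, $d\geq 3$, whose free surface is randomly rough. The dimension is fixed, the temperature and the external field are arbitrary, no terms are added to the Hamiltonian, and the rough part of the surface may have arbitrarily small density. In every metastate, the pure states form an ultrametric space, the overlaps at all depths are monotone functions of a single overlap, and their law is a mixture of Ruelle probability cascades.
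\end{abstract}

\section{Introduction and main results.}

The ultrametric organization of pure states was found in \cite{MPSTV} as a consequence of Parisi's solution of the Sherrington-Kirkpatrick model. Whether it survives on a finite-dimensional lattice has been disputed ever since (see \cite{CGGPV}, \cite{HYD}, \cite{JK} for conflicting numerical evidence). By a theorem of Panchenko \cite{Pan13}, ultrametricity follows from the Ghirlanda-Guerra identities \cite{GG98} for all powers of the overlap, and for mean-field models with even interactions it is now known without any perturbation \cite{AL}. For the Edwards-Anderson model in fixed dimension, one has the identities for the first power of the link overlap \cite{CG07}, \cite{Chatt09} and the corresponding stochastic stability \cite{AD}. These do not suffice, since they also hold for the sum of the overlaps of two independent cascades, which is not ultrametric.

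Ultrametricity on a lattice has therefore been proved only by adding interactions or by passing to a mean-field limit. Contucci, Mingione and Starr \cite{CMS} add a generic perturbation to the Hamiltonian. Read \cite{Read} works with mixed $p$-spin interactions, assumes that there are countably many pure states and finitely many values of the overlap, and leaves the exclusion of non-ultrametric states as an open problem. Aronow, Lopatto, Marinari and Parisi \cite{ALMP} obtain the cascade for local overlaps, in a Gaussian external field, in the limit $d\to\infty$.

Here we prove ultrametricity in each fixed dimension $d\geq 3$, with nearest-neighbor pair interactions only and with no assumption on the pure states, for a semi-infinite sample or a film with a rough free surface. The conclusion is exact at every distance from the surface. We do need the roughness: the problem remains open for a perfectly flat surface and for the whole lattice $\Z^d$. As in \cite{CMS} and \cite{Read}, the results determine the form of replica symmetry breaking and do not decide whether it occurs.

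Fix $d\geq 3$ and write the sites of $\Z^d$ as $x=(y,z)$, where $y\in\Z^{d-1}$ is the horizontal position and $z$ is the height. Let $(\eta_y)$ be i.i.d. nonnegative integers whose law has unbounded support. For example, they may be geometric with $\p(\eta_y>0)$ as small as we like. Given a depth $b\in\{0,1,\ldots,\infty\}$, the sample is
\[
D=\bigl\{(y,z)\in\Z^d : -b\leq z\leq \eta_y\bigr\}.
\]
It is a half-space when $b=\infty$ and a film otherwise. Let $(J_e)$ be i.i.d. couplings on the nearest-neighbor edges of $\Z^d$, independent of $(\eta_y)$, whose law has an everywhere positive density, for instance a Gaussian one. We call $\omega=(\eta,J)$ the disorder and write $\sigma_A=\prod_{x\in A}\sigma_x$. For $\beta>0$ and $h\in\mathbb{R}$, a Gibbs state for $\omega$ is a probability measure on $\{-1,+1\}^{\Z^d}$ that satisfies the DLR equations for the formal weight $\exp H_\omega$, where
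\begin{equation}
H_\omega(\sigma)=\beta\sum_{e\subseteq D}J_e\sigma_e+h\sum_{x\in\Z^d}\sigma_x.
\label{Ham}
\end{equation}
The spins outside $D$ are independent of everything else, and we keep them only to have a fixed configuration space. Let $\Obs$ be the set of functions of finitely many spins, which we require to be even under $\sigma\mapsto-\sigma$ when $h=0$. It is spanned by $(\sigma_A)_{A\in\A}$, where $\A$ consists of all finite subsets of $\Z^d$ when $h\neq0$ and of those of even cardinality when $h=0$.

The thermodynamic limit is described by a metastate \cite{AW}, \cite{NS97}. For a state $\Gamma$ and a positive $W\in\Obs$, let $\Gamma^W$ be the state with density $W/\Gamma(W)$ with respect to $\Gamma$. If $\omega$ and $\omega'$ differ in finitely many coordinates, then
\[
W_{\omega,\omega'}=\exp(H_{\omega'}-H_\omega)
\]
is a well-defined element of $\Obs$. A \emph{metastate} is a joint law of the disorder $\omega$ and a random state $\Gamma$ with the following properties.
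\begin{enumerate}
\item[(M1)] The disorder has the law given above, and $\Gamma$ is almost surely a Gibbs state for $\omega$.
\item[(M2)] The law of $(\omega,\Gamma)$ is invariant under the horizontal translations $\theta_y$, $y\in\Z^{d-1}$.
\item[(M3)] Let $F$ be a finite set of coordinates of $\omega$, let $\omega^F$ be $\omega$ with these coordinates set to zero, and let $\Gamma_F=\Gamma^W$ with $W=W_{\omega,\omega^F}$. Then $(\omega^F,\Gamma_F)$ is independent of the coordinates of $\omega$ in $F$.
\end{enumerate}
Condition (M3) is the usual covariance under local changes of the disorder. A metastate is indecomposable if it is not a mixture of two different metastates.

Metastates arise from the standard construction. Take the Gibbs measure in which only the edges inside $D\cap[-L,L]^d$ interact, translate it together with $\omega$ by a uniform vector in $[-L,L]^{d-1}\cap\Z^{d-1}$, and pass to a subsequential limit in law. The limit satisfies (M1) and (M2). With probability tending to one, $\Gamma_F$ is the finite-volume measure for the disorder $\omega^F$, and (M3) follows because $(\omega,\Gamma)\mapsto\Gamma_F$ is continuous. Fixed or horizontally periodic boundary conditions on the box work in the same way. From now on we fix an arbitrary metastate and denote its expectation by $\e$. The replicas $(\sigma^l)_{l\geq1}$ are i.i.d. samples from $\Gamma$, and $\la\cdot\ra$ is the average over them.

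\smallskip
\noindent
\textbf{Ultrametricity of the overlaps.} Let $B_M=[-M,M]^{d-1}\cap\Z^{d-1}$. For a bounded function $X$ of the disorder and the replicas, set
\[
\Av X=\limsup_{M\to\infty}\frac{1}{|B_M|}\sum_{y\in B_M}X\circ\theta_y.
\]
By the ergodic theorem, this is almost surely a limit and equals the conditional expectation of $X$ given the invariant events. In particular,
\begin{equation}
\e\la fX\ra=\e\la f\Av X\ra\quad\mbox{for every bounded invariant } f.
\label{erg}
\end{equation}
Define $R^A_{l,l'}=\Av \sigma^l_A\sigma^{l'}_A$ for $A\in\A$. By an \emph{overlap} we mean a non-random finite convex combination of the arrays $R^A$, or a limit in probability of such combinations.

\begin{theorem}\label{ThU}
In every metastate, every overlap $R$ satisfies, almost surely,
\begin{equation}
R_{1,2}\geq 0\quad\mbox{and}\quad R_{2,3}\geq\min(R_{1,2},R_{1,3}).
\label{ultra}
\end{equation}
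\end{theorem}

\noindent
\textit{Example 1.} The link overlap of a slab $\{-a'\leq z\leq -a\}$, with $0\leq a\leq a'\leq b$ and $a'$ finite, is a convex combination of the $R^e$, so it is ultrametric. In terms of finite systems, the link overlap in the window $B_M\times[-a',-a]$ violates (\ref{ultra}) by more than $\varepsilon$ with a probability that vanishes when $L\to\infty$ along the subsequence and then $M\to\infty$.

\smallskip
\noindent
\textit{Example 2.} The site overlap $S$ of a slab is an overlap when $h\neq0$, and $S^2$ is an overlap when $h=0$. Indeed, if $S_M$ is the site overlap in the window, then $S_M^2$ is a convex combination of products $\sigma_A^1\sigma_A^2$ with $|A|$ even, and $\Av S_M^2\to S^2$ in $L^1$.

\smallskip
\noindent
\textit{Example 3.} Let $b=\infty$ and let $Q_M$ be the link overlap in $B_M\times[-M,0]$. Any subsequential limit $Q$ of $Q_M$ in probability is invariant, so $\Av Q_M\to Q$ along the subsequence. Thus the bulk overlap $Q$ is ultrametric whenever it exists.

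\smallskip
\noindent
\textbf{Cascades and pure states.} Enumerate $\A$ as $(A_j)_{j\geq1}$ and consider the overlap
\[
q_{l,l'}=\sum_{j\geq1}2^{-j}R^{A_j}_{l,l'}.
\]
For a probability measure $\zeta$ on $[0,1]$, let ${\rm RPC}(\zeta)$ be the law of the off-diagonal overlap array of the Ruelle probability cascade in which the overlap of two replicas has law $\zeta$. When $\zeta$ has infinite support, this law is defined as a weak limit (see \cite[Section 2.4]{PanBook}).

\begin{theorem}\label{ThC}
There is a random element $U=U(\omega,\Gamma)$, independent of $\omega$ and constant if the metastate is indecomposable, such that, conditionally on $U$, the following hold for every overlap $R$.
\begin{enumerate}
\item[(i)] The array $(R_{l,l'})_{l\neq l'}$ has law ${\rm RPC}(\zeta)$, where $\zeta$ is the conditional law of $R_{1,2}$.
\item[(ii)] There is a nondecreasing function $\lambda$ such that $R_{1,2}=\lambda(q_{1,2})$ almost surely.
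\end{enumerate}
\end{theorem}

\noindent
Part (ii) is a form of the overlap equivalence studied numerically in \cite{CGGV}: the site and link overlaps at all depths live on the same tree.

The last result concerns the pure states themselves. Let $\mu^1,\mu^2,\ldots$ be sampled independently from the decomposition of $\Gamma$ into extremal Gibbs states \cite[Chapter 7]{Georgii}, and put
\[
\dist(\mu^1,\mu^2)^2=\sum_{j\geq1}2^{-j}\Av\bigl(\mu^1(\sigma_{A_j})-\mu^2(\sigma_{A_j})\bigr)^2.
\]
When $h=0$, we identify a pure state with its global spin flip.

\begin{theorem}\label{ThP}
Almost surely, $\dist(\mu^1,\mu^2)=0$ only if $\mu^1=\mu^2$, and
\[
\dist(\mu^2,\mu^3)\leq\max\bigl(\dist(\mu^1,\mu^2),\dist(\mu^1,\mu^3)\bigr).
\]
Let $\alpha=\p(\mu^1\neq\mu^2\mid U)$. Conditionally on $U$, the decomposition of $\Gamma$ consists of a single pure state if $\alpha=0$, is purely atomic with Poisson-Dirichlet ${\rm PD}(\alpha,0)$ weights if $0<\alpha<1$, and has no atoms if $\alpha=1$.
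\end{theorem}

\noindent
The obstacle in the Edwards-Anderson model is that the identities for higher powers of the overlap come from multi-spin interactions, which (\ref{Ham}) does not contain. Such interactions can be simulated by nearest-neighbor ones, but building the simulation inside the sample would destroy the couplings that we want to study. Above a rough surface it can be built without touching any existing coupling. It then reaches only the surface spins, and the main point is that this is enough: every bulk observable has the same expectation, in all Gibbs states at once, as some observable of the surface.

\section{Ghirlanda-Guerra identities from the surface.}

We begin with two lemmas in which the disorder is fixed. For $g,g'\in\Obs$, write
\[
g\simeq g'\quad\mbox{if } \mu(g)=\mu(g') \mbox{ for every Gibbs state $\mu$ for $\omega$}.
\]
A Gibbs state reweighted by a positive bounded tail function is again a Gibbs state. Therefore $g\simeq g'$ implies
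\begin{equation}
\mu(Xg)=\mu(Xg')\quad\mbox{for every Gibbs state $\mu$ and bounded tail function } X.
\label{tail}
\end{equation}
Let $T=\{(y,\eta_y):y\in\Z^{d-1}\}$ be the set of the tops of the columns, and let $e_1,\ldots,e_d$ be the coordinate vectors. The first lemma is a local version of the invertibility of the transfer matrix.

\begin{lemma}\label{LemUC}
For almost every $\omega$ and every $g\in\Obs$, there is $\tilde g\in\Obs$ that depends only on the spins in $T$ and satisfies $\tilde g\simeq g$.
\end{lemma}

\noindent
\textbf{Proof.} Choose $z_0\geq1$ with $\p(\eta_y\geq z_0)<1/(2d)$. By counting self-avoiding paths, the connected components of $\{y:\eta_y\geq z_0\}$ are almost surely finite, and hence so are those of $D\cap\{z\geq z_0\}$. Fix an $\omega$ with this property and with all $J_e\neq0$. After averaging over the spins outside $D$, we may assume that $g$ depends only on a finite set $S_0\subseteq D$.

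We first show how to remove the dependence on one site $x\in D\setminus T$. The site $x'=x+e_d$ belongs to $D$. Let $N(x)$ consist of $x'$ and of its neighbors in $D$ other than $x$. All sites of $N(x)$ are strictly higher than $x$. Let $P$ denote the conditional expectation given all spins except $\sigma_{x'}$, which is the same in every Gibbs state. The values of $P\sigma_{x'}$ at $\sigma_x=\pm1$ are
\[
t_\pm=\tanh\Bigl(\pm\beta J_{xx'}+h+\beta\sum_{v\in N(x)\setminus\{x'\}}J_{x'v}\sigma_v\Bigr),
\]
and $t_+\neq t_-$ because $J_{xx'}\neq0$. Let $G_\pm$ be the function $Pg$ with $\sigma_x$ set to $\pm1$, and define
\[
g'=\frac{(\sigma_{x'}-t_-)\,G_+ +(t_+-\sigma_{x'})\,G_-}{t_+-t_-}.
\]
The functions $t_\pm$ and $G_\pm$ depend on neither $\sigma_x$ nor $\sigma_{x'}$. Hence $Pg'=G_\pm$ when $\sigma_x=\pm1$, so $Pg'=Pg$ and $g'\simeq g$. The function $g'$ depends only on $(S_0\setminus\{x\})\cup N(x)$. If $h=0$, the global flip sends $G_\pm$ to $G_\mp$ and $t_\pm$ to $-t_\mp$, so $g'$ is even.

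Let $S$ be the smallest set that contains $S_0$ and contains $N(x)$ for each $x\in S\setminus T$. A step from $x$ to a site of $N(x)$ increases the height and follows a path in $D$ that does not go below $x$. An infinite chain of such steps would produce an infinite component of $D\cap\{z\geq z_0\}$, so $S$ is finite by K\"onig's lemma. Now remove the sites of $S\setminus T$ one at a time, in order of nondecreasing height. A removed site never reappears, and the final function depends only on $S\cap T$.
\qed

\medskip
\noindent
We call $\omega'$ a \emph{modification} of $\omega$ if the two differ in finitely many coordinates and all heights in $\omega'$ lie in the support of the law of $\eta_y$. The next lemma rests on the known ability of Ising pair interactions to simulate arbitrary ones \cite{DC}, and its last step is the usual construction of a restricted Boltzmann machine with one hidden spin per configuration \cite{LB}. We give the details because the simulation must leave the sample intact.

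\begin{lemma}\label{LemSim}
Let $w\in\Obs$ be positive and depend only on the spins in $T$. There are modifications $\omega_i$ of $\omega$, constants $c_i>0$ and positive $w_i\in\Obs$ such that $w_i\simeq c_iW_{\omega,\omega_i}$ and $w_i\to w$ uniformly.
\end{lemma}

\noindent
\textbf{Proof.} Let $w$ depend on the spins $\tau_1,\ldots,\tau_k$ at the tops of the columns $y^1,\ldots,y^k$. Let $\mathcal{C}$ be the set of positive functions of these spins that can be approximated as in the statement. It is closed under multiplication by positive constants and under limits that are positive.

\smallskip
\emph{Step 1.} For each $m\geq k$, we construct disjoint finite connected sets $V_1,\ldots,V_m$ above $D$ such that any two are joined by an edge and, for $i\leq k$, the set $V_i$ contains the site directly above the top of column $y^i$.

Choose $y^{k+1},\ldots,y^m$ so that all $m$ columns are distinct. Ignoring $D$ for the moment, start an upward path from each site $(y^i,0)$. In this paragraph only, relabel the paths so that their first coordinates satisfy $y^1_1\geq\ldots\geq y^m_1$, and choose integers $r_1>\ldots>r_m>y^1_1$. At height $i$, the $i$th path moves in the direction $e_1$ until its first coordinate is $r_i$, and then continues upward. It meets no other path: at that height the paths $j<i$ have first coordinate $r_j>r_i$, and the paths $j>i$ are still in the columns $y^j\neq y^i$ with $y_1^j\leq y_1^i$. At height $m+1$, each path moves within its own hyperplane $\{y_1=r_i\}$ to the column $r_ie_1$, and it is vertical from there on. For each pair $i<j$, choose a separate height above $m+1$, and at that height attach to the $i$th path the horizontal segment from $r_ie_1+e_2$ to $r_je_1+e_2$. This segment is adjacent to the paths $i$ and $j$ and is disjoint from all paths and all other segments. Here we used that $e_2$ is horizontal, that is, $d\geq3$. Stop the paths above the last segment.

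Translate this finite pattern upward until it lies above $D$, and extend the paths in the columns $y^1,\ldots,y^k$ downward to the sites just above $T$. This gives $V_1,\ldots,V_m$. Any one of these sets can be made arbitrarily large by prolonging its path upward.

\smallskip
\emph{Step 2.} We claim that, for any real numbers $K_{ij}$,
\begin{equation}
\sum_{\tau_{k+1},\ldots,\tau_m=\pm1}\exp\Bigl(\sum_{i<j\leq m}K_{ij}\tau_i\tau_j+\sum_{i\leq m}h_i\tau_i\Bigr)\in\mathcal{C},
\label{pair}
\end{equation}
where all $h_i=0$ if $h=0$, and the $h_i$ are arbitrary if $h\neq0$.

Raise finitely many columns so that the new sample $D'$ contains all $V_i$. This is possible because the heights have unbounded support. Keep the couplings inside $D$, and define $J'$ on the new edges of $D'$ as follows. Set $\beta J'_e=a$ on all edges inside each $V_i$ and, for $i\leq k$, on the vertical edge from the top of column $y^i$ to $V_i$. Set $\beta J'_e=K_{ij}$ on one edge between $V_i$ and $V_j$. Set $J'_e=0$ on all other new edges.

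In any Gibbs state for $\omega$, the spins in $D'\setminus D$ are independent of the rest, with weights $e^{h\sigma_x}$. Thus $W_{\omega,\omega'}$ is equivalent under $\simeq$ to its average over these spins, which is a function of $\tau_1,\ldots,\tau_k$. Divide this average by $e^{a}$ for each edge that was given the value $a$, and let $a\to\infty$. The surviving configurations are constant on each $V_i$, and the constant is $\tau_i$ when $i\leq k$. Up to a constant factor, the limit is the function in (\ref{pair}) with $h_i=h|V_i|$, which proves the claim when $h=0$.

When $h\neq0$, use one more set $V_{m+1}$, divide by $\exp(|h||V_{m+1}|)$ and let $|V_{m+1}|\to\infty$. Only $\tau_{m+1}=\sgn h$ survives. We obtain (\ref{pair}) with $h_i=h|V_i|+K_{i,m+1}\sgn h$, and these numbers are arbitrary.

\smallskip
\emph{Step 3.} Suppose that $h=0$, so that $w$ is even, and rescale $w$ so that $w>1$. For $s\in\{-1,+1\}^k$ with $s_1=1$, let
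\[
\ell_s(\tau)=\log(w(s)-1)+a\sum_{i=2}^k(s_i\tau_1\tau_i-1).
\]
As $a\to\infty$,
\[
\sum_{u_s=\pm1}\exp\Bigl(\frac{1+u_s\tau_1}{2}\,\ell_s(\tau)\Bigr)=1+e^{\ell_s(\tau)}\longrightarrow 1+(w(s)-1)\,I(\tau=\pm s).
\]
Since $\tau_1^2=1$, the exponent on the left is a constant plus pair interactions among $u_s,\tau_1,\ldots,\tau_k$. The product over $s$ of the left-hand sides therefore belongs to $\mathcal{C}$ by (\ref{pair}), and it converges to $w$.

If $h\neq0$, apply the same formula to the even function $w(\tau_0\tau_1,\ldots,\tau_0\tau_k)$ of $k+1$ variables and then set $\tau_0=1$. The interactions with $\tau_0$ become fields, which (\ref{pair}) now allows.
\qed

\medskip
\noindent
We now return to the metastate. Let $\e_\omega$ be the expectation under a regular conditional law of $\Gamma$ given $\omega$. We call a bounded measurable function $f(\omega,\sigma^1,\ldots,\sigma^n)$ \emph{macroscopic} if it is invariant under horizontal translations and is unchanged when finitely many spins or coordinates of $\omega$ are changed. The functions $R^A_{l,l'}$ are macroscopic.

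The first identity below is stochastic stability under every local interaction in $\Obs$, including those that are absent from (\ref{Ham}). The second is an analogue of the identities of De Sanctis and Franz \cite{DF} for diluted mean-field models.

\begin{proposition}\label{PropS}
Let $f$ be a macroscopic function of $n$ replicas. For almost every $\omega$ and all positive $W\in\Obs$,
\begin{equation}
\e_\omega\frac{\bigl\la f\prod_{l=1}^nW(\sigma^l)\bigr\ra}{\la W\ra^n}=\e\la f\ra.
\label{stab1}
\end{equation}
Suppose in addition that $\e_\omega\la f\phi(\sigma^1)\ra=0$ almost surely for each $\phi\in\Obs$. Then, for almost every $\omega$, all $\phi\in\Obs$ and all positive $W\in\Obs$,
\begin{equation}
\e_\omega\frac{\bigl\la f\phi(\sigma^1)\prod_{l=2}^nW(\sigma^l)\bigr\ra}{\la W\ra^n}=0.
\label{stab2}
\end{equation}
\end{proposition}

\noindent
\textbf{Proof.} As observed in \cite{NS97}, $\e_\omega\la f\ra$ is an invariant function of the ergodic field $\omega$, so it is almost surely constant. In (\ref{stab1}) we may subtract this constant from $f$. Thus in both cases we have
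\begin{equation}
\e_\omega\la f\phi(\sigma^1)\ra=0\quad\mbox{almost surely},
\label{start}
\end{equation}
with $\phi=1$ in the first case and with any $\phi\in\Obs$ in the second. Denote the left-hand side of (\ref{stab1}) or (\ref{stab2}) by $\Theta(W)$. We must show that $\Theta(W)=0$.

First let $W=W_{\omega,\omega'}$ for a modification $\omega'$. Fix a finite set $F$ of coordinates, and let $\kappa(\omega^F,\cdot)$ be the conditional law of $\Gamma_F$ given $\omega^F$. By (M3), this is also its conditional law given $\omega$. For $\omega'$ that agrees with $\omega$ outside $F$, define
\[
\Phi(\omega')=\int\bigl\la f\phi(\sigma^1)\bigr\ra_{\nu,\omega'}\,\kappa(\omega^F,d\nu),
\]
where the replicas in $\la\cdot\ra_{\nu,\omega'}$ are sampled from $\nu$ reweighted by $W_{\omega^F,\omega'}$. Note that $f$ does not depend on the coordinates in $F$.

By (\ref{start}), $\Phi(\omega)=0$ almost surely. Moreover, $\Phi$ is continuous in the couplings in $F$, and their law has full support. By Fubini's theorem, for almost every $\omega$ we therefore have $\Phi(\omega')=0$ for all modifications $\omega'$ that agree with $\omega$ outside $F$. Since $W_{\omega^F,\omega'}=W_{\omega^F,\omega}W_{\omega,\omega'}$, this says that
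\begin{equation}
\e_\omega\frac{\bigl\la f\phi(\sigma^1)\prod_{l=1}^nW(\sigma^l)\bigr\ra}{\la W\ra^n}=0\quad\mbox{for } W=W_{\omega,\omega'}.
\label{mod}
\end{equation}
There are countably many sets $F$, and $\Obs$ has a countable basis, so one null set serves for all $\omega'$ and all $\phi$ under consideration. In the first case, (\ref{mod}) is the equation $\Theta(W_{\omega,\omega'})=0$. In the second case we get the same equation by replacing $\phi$ with $\phi/W$.

Next, $W\simeq W'$ implies $\Theta(W)=\Theta(W')$. Indeed, the denominators agree. In the numerator, a replica that carries a factor $W$ enters the rest of the integrand only through $f$, which is a tail function of that replica. So (\ref{tail}) lets us replace these factors one at a time. Also, multiplying $W$ by a positive constant multiplies $\Theta(W)$ by a positive constant, and $\Theta$ is continuous under uniform convergence to a positive element of $\Obs$. Lemma \ref{LemSim} now gives $\Theta(w)=0$ for every positive $w\in\Obs$ that depends only on the spins in $T$.

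Finally, let $W\in\Obs$ be any positive function, and take $\tilde W\simeq W$ from Lemma \ref{LemUC}. Although $\tilde W$ need not be positive, $1+t(\tilde W-1)$ is positive for small $t\geq0$. For such $t$,
\[
\Theta\bigl(1+t(W-1)\bigr)=\Theta\bigl(1+t(\tilde W-1)\bigr)=0.
\]
The left-hand side is analytic in $t$ in a complex neighborhood of $[0,1]$, because $\la W\ra$ lies in a fixed compact subset of $(0,\infty)$. Hence it also vanishes at $t=1$.
\qed

\medskip
\noindent
To use (\ref{stab2}), we need to center $f$ with respect to all spatial averages of one replica. Fix a countable $\pi$-system of events, each depending on finitely many coordinates of $\omega$, that contains the sure event and generates the $\sigma$-algebra of $\omega$. Let $(X_j)_{j\geq1}$ enumerate the products $\chi(\omega)\sigma_A$, where $\chi$ is the indicator of such an event and $A\in\A$, and define
\[
U_j(\omega,\sigma)=\Av X_j,\qquad U=(U_j)_{j\geq1}.
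\]
Each $U_j$ is macroscopic. The next statement is the single-replica equivalence that Newman, Read and Stein \cite{NRS} proved for mixed $p$-spin interactions. As in \cite[Lemma 3]{CP}, it follows by recognizing an identity with $n=1$ as a mean square.

\begin{proposition}\label{PropU}
Almost surely, $U(\omega,\sigma^1)=U(\omega,\sigma^2)$, so $U$ is a function of $(\omega,\Gamma)$. It is independent of $\omega$, and it is constant if the metastate is indecomposable.
\end{proposition}

\noindent
\textbf{Proof.} Let $X_j=\chi\sigma_A$, and write $X_j^l$ and $U_j^l$ for the values at $(\omega,\sigma^l)$. Apply (\ref{stab1}) with $n=1$, $f=U_j^1$ and $W=1+t\sigma_A$. Differentiating at $t=0$ gives $\e_\omega\la U_j^1(\sigma_A^1-\sigma_A^2)\ra=0$. Multiplying by $\chi$, integrating and using (\ref{erg}), we get
\[
0=\e\bigl\la U_j^1(X_j^1-X_j^2)\bigr\ra=\e\bigl\la U_j^1(U_j^1-U_j^2)\bigr\ra=\frac12\,\e\bigl\la(U_j^1-U_j^2)^2\bigr\ra.
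\]
This proves the first assertion. Every bounded function of $U$ is invariant, so its conditional expectation given $\omega$ is constant, and $U$ is independent of $\omega$.

Consequently, conditioning on an event $\{U\in B\}$ of positive probability preserves (M1) and (M2). It also preserves (M3), since $U$ is the $\Gamma_F$-almost sure value of $U(\omega^F,\cdot)$ and is thus a function of $(\omega^F,\Gamma_F)$. If $U$ is not constant, such conditioning decomposes the metastate.
\qed

\medskip
\noindent
Let $\bR_{l,l'}=(R^A_{l,l'})_{A\in\A}$, and let $\e_U$ be the conditional expectation given $U$. We can now prove the full family of Ghirlanda-Guerra identities.

\begin{proposition}\label{PropGG}
For almost every value of $U$, all $n\geq1$, all bounded measurable functions $f$ of $(\bR_{l,l'})_{l,l'\leq n}$ and all bounded measurable $\psi$,
\begin{equation}
\e_U\bigl\la f\psi(\bR_{1,n+1})\bigr\ra=\frac1n\,\e_U\la f\ra\,\e_U\bigl\la\psi(\bR_{1,2})\bigr\ra+\frac1n\sum_{l=2}^n\e_U\bigl\la f\psi(\bR_{1,l})\bigr\ra.
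\label{GG}
\end{equation}
\end{proposition}

\noindent
\textbf{Proof.} For a bounded measurable function $v$, let
\[
f_0=v(U)\bigl(f-\e_U\la f\ra\bigr),
\]
with $U$ evaluated at $(\omega,\sigma^1)$. This function is macroscopic. By (\ref{erg}),
\[
\e\la f_0X_j^1\ra=\e\la f_0U_j\ra=0\quad\mbox{for all } j.
\]
By the choice of $(X_j)$, it follows that $\e_\omega\la f_0\sigma_A^1\ra=0$ almost surely for every $A\in\A$. So (\ref{stab2}) applies to $f_0$. Taking $\phi=\sigma_A$ and $W=1+t\sigma_A$, differentiating at $t=0$ and integrating over $\omega$, we obtain
\begin{equation}
\e\Bigl\la f_0\Bigl(\sum_{l=2}^nK(\sigma^1,\sigma^l)-nK(\sigma^1,\sigma^{n+1})\Bigr)\Bigr\ra=0
\label{kernel}
\end{equation}
for $K(\sigma,\sigma')=\sigma_A\sigma'_A$.

The linear span of these kernels is an algebra, since $\sigma_A\sigma_{A'}=\sigma_{A\triangle A'}$. It contains the averages over $B_M$ that converge almost surely to $R^A$. By bounded convergence, (\ref{kernel}) therefore holds with $\psi(\bR_{1,l})$ in place of $K(\sigma^1,\sigma^l)$, for every polynomial $\psi$ in finitely many coordinates. Since $v$ is arbitrary, and the replicas are exchangeable given $U$ by Proposition \ref{PropU}, this gives
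\[
\e_U\Bigl\la f\Bigl(\sum_{l=2}^n\psi(\bR_{1,l})-n\psi(\bR_{1,n+1})\Bigr)\Bigr\ra=-\e_U\la f\ra\,\e_U\bigl\la\psi(\bR_{1,2})\bigr\ra
\]
almost surely, which is (\ref{GG}). One null set serves for all $n$ and all monomials $f$ and $\psi$. Outside this set, the monotone class theorem extends (\ref{GG}) to all bounded measurable $f$ and $\psi$.
\qed

\section{Proof of the main results.}

We will use the following consequence of the Dovbysh-Sudakov representation, Talagrand's positivity principle and Panchenko's ultrametricity theorem (see \cite{Pan13} and \cite[Section 2.4]{PanBook}).

\smallskip
\noindent
(P) \emph{Let $(R_{l,l'})_{l,l'\geq1}$ be a symmetric nonnegative definite random array with entries in $[-1,1]$, whose law is invariant under finite permutations of the indices. Suppose that its off-diagonal entries satisfy the Ghirlanda-Guerra identities, as in (\ref{GG}), for all $n$ and all bounded measurable $f$ and $\psi$. Then (\ref{ultra}) holds almost surely, and the off-diagonal array has law ${\rm RPC}(\zeta)$, where $\zeta$ is the law of $R_{1,2}$.}

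\medskip
\noindent
\textbf{Proof of Theorems \ref{ThU} and \ref{ThC}.} The properties of $U$ were proved in Proposition \ref{PropU}, and we now work conditionally on $U$. Each array $R^A$ is almost surely a limit of Gram matrices, so it is nonnegative definite. Any overlap $R$ is an almost sure limit, along a subsequence, of convex combinations of these arrays. Hence it is nonnegative definite, and $R_{l,l'}$ is a measurable function of $\bR_{l,l'}$ that is the same for all pairs. By Proposition \ref{PropGG}, $R$ satisfies the assumptions of (P). This proves Theorem \ref{ThU} and part (i) of Theorem \ref{ThC}.

For part (ii) we use Panchenko's synchronization argument \cite{Pan15}. Let $R$ and $\tilde R$ be two overlaps. Suppose that the support of $(R_{1,2},\tilde R_{1,2})$ contains points $(r,s)$ and $(r',s')$ with $r<r'$ and $s>s'$. Applying (\ref{GG}) with $n=2$ to the indicators of small neighborhoods of these points, we see that the event
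\[
R_{1,2}<R_{1,3},\qquad \tilde R_{1,2}>\tilde R_{1,3}
\]
has positive probability. On this event, ultrametricity gives $R_{2,3}=R_{1,2}$ and $\tilde R_{2,3}=\tilde R_{1,3}$. Then $(R+\tilde R)_{2,3}$ is strictly smaller than both $(R+\tilde R)_{1,2}$ and $(R+\tilde R)_{1,3}$, contradicting the ultrametricity of the overlap $(R+\tilde R)/2$. So the support is totally ordered coordinatewise.

Apply this to $R^{A_j}$ and $(q-2^{-j}R^{A_j})/(1-2^{-j})$. It follows that any two points $(r,u)$ and $(r',u')$ in the support of $(R^{A_j}_{1,2},q_{1,2})$ with $u\leq u'$ satisfy
\[
0\leq r'-r\leq 2^j(u'-u).
\]
Thus $R^{A_j}_{1,2}$ is a nondecreasing function of $q_{1,2}$. This property passes to convex combinations and, by taking the upper limit of the corresponding functions, to their almost sure limits.
\qed

\medskip
\noindent
\textbf{Proof of Theorem \ref{ThP}.} We recall the following facts from \cite[Chapter 7]{Georgii}. For $\Gamma$-almost every $\sigma$, the Gibbs measures in increasing boxes with boundary condition $\sigma$ converge to a pure state $\mu_{\omega,\sigma}$, which is a version of $\Gamma$ conditioned on the tail $\sigma$-algebra. We may take $\mu^l=\mu_{\omega,\sigma^l}$. Given these states, the replicas are independent with laws $\mu^l$, and each $\mu^l$ is trivial on the tail.

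The function $R^A_{1,2}$ is a tail function of each replica separately, so it is almost surely constant under $\mu^1\otimes\mu^2$. It therefore equals its mean under this measure, and bounded convergence gives
\[
R^A_{1,2}=\Av\mu^1(\sigma_A)\mu^2(\sigma_A).
\]
To identify the self-overlap, consider
\[
Y(\omega,\sigma)=\sum_{j\geq1}2^{-j}\mu_{\omega,\sigma}(\sigma_{A_j})^2.
\]
This function is bounded and measurable, and it is even in $\sigma$ when $h=0$. Hence it is an $L^1$ limit of linear combinations of the $X_j$. Since $\Av$ is a contraction in $L^1$, we get $\Av Y=q^*(U)$ for some measurable function $q^*$. By Proposition \ref{PropU}, this value is the same for all replicas. Expanding the square in the definition of the distance, we obtain
\begin{equation}
\dist(\mu^1,\mu^2)^2=2\bigl(q^*(U)-q_{1,2}\bigr),
\label{distq}
\end{equation}
and the ultrametric inequality follows from Theorem \ref{ThU}.

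Next, let $X=\sum_j2^{-j}(\mu^1(\sigma_{A_j})-\mu^2(\sigma_{A_j}))^2$. By (\ref{erg}),
\[
\e\bigl\la X\,I(\Av X=0)\bigr\ra=0.
\]
So, almost surely, $\dist(\mu^1,\mu^2)=0$ implies that $\mu^1$ and $\mu^2$ agree on $\Obs$. If $h\neq0$, they are equal. If $h=0$, their symmetrizations under the global flip are equal, and by the uniqueness of the extremal decomposition they coincide up to the flip.

Finally, condition on $U$ and partition the replicas according to their pure states. By (\ref{distq}), two different indices $l$ and $l'$ are in the same block exactly when $q_{l,l'}=q^*(U)$, which has probability $1-\alpha$. Take $\psi$ in (\ref{GG}) to be the indicator of this equality. Given the partition of the first $n$ replicas, the next one then joins a given block of size $k$ with probability
\[
\frac{1-\alpha}{n}+\frac{k-1}{n}=\frac{k-\alpha}{n}.
\]
This is the Chinese restaurant process with parameters $(\alpha,0)$. It has a single block if $\alpha=0$ and only singletons if $\alpha=1$. For $0<\alpha<1$, its ranked block frequencies have law ${\rm PD}(\alpha,0)$ and sum to one \cite[Section 3.2]{Pitman}. By the law of large numbers, the positive block frequencies are the weights of the atoms in the decomposition of $\Gamma$, and the theorem follows.
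\qed

\begin{thebibliography}{99}

\bibitem{AW} Aizenman, M., Wehr, J. (1990) Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130.

\bibitem{AD} Arguin, L.-P., Damron, M. (2011) Short-range spin glasses and random overlap structures. \emph{J. Stat. Phys.} 143. arXiv:1010.2677.

\bibitem{AL} Aronow, P. M., Lopatto, P. Overlap structure of mixed even $p$-spin models. arXiv:2609.17442.

\bibitem{ALMP} Aronow, P. M., Lopatto, P., Marinari, E., Parisi, G. The local overlap law for the Edwards-Anderson model in high dimension. arXiv:2612.47098.

\bibitem{Chatt09} Chatterjee, S. The Ghirlanda-Guerra identities without averaging. arXiv:0911.4520.

\bibitem{CP} Chen, W.-K., Panchenko, D. (2013) An approach to chaos in some mixed $p$-spin models. \emph{Probab. Theory Related Fields} 157.

\bibitem{CG07} Contucci, P., Giardin\`a, C. (2007) The Ghirlanda-Guerra identities. \emph{J. Stat. Phys.} 126.

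\bibitem{CGGPV} Contucci, P., Giardin\`a, C., Giberti, C., Parisi, G., Vernia, C. (2007) Ultrametricity in the Edwards-Anderson model. \emph{Phys. Rev. Lett.} 99.

\bibitem{CGGV} Contucci, P., Giardin\`a, C., Giberti, C., Vernia, C. (2006) Overlap equivalence in the Edwards-Anderson model. \emph{Phys. Rev. Lett.} 96.

\bibitem{CMS} Contucci, P., Mingione, E., Starr, S. (2013) Factorization properties in $d$-dimensional spin glasses. Rigorous results and some perspectives. \emph{J. Stat. Phys.} 151. arXiv:1212.5281.

\bibitem{DC} De las Cuevas, G., Cubitt, T. S. (2016) Simple universal models capture all classical spin physics. \emph{Science} 351. arXiv:1406.5955.

\bibitem{DF} De Sanctis, L., Franz, S. (2009) Self-averaging identities for random spin systems. In \emph{Spin Glasses: Statics and Dynamics}. Birkh\"auser.

\bibitem{Georgii} Georgii, H.-O. (2011) \emph{Gibbs Measures and Phase Transitions}, 2nd edition. De Gruyter.

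\bibitem{GG98} Ghirlanda, S., Guerra, F. (1998) General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. \emph{J. Phys. A} 31.

\bibitem{HYD} Hed, G., Young, A. P., Domany, E. (2004) Lack of ultrametricity in the low-temperature phase of three-dimensional Ising spin glasses. \emph{Phys. Rev. Lett.} 92.

\bibitem{JK} J\"org, T., Krzakala, F. (2008) Comment on ``Ultrametricity in the Edwards-Anderson model''. \emph{Phys. Rev. Lett.} 100.

\bibitem{LB} Le Roux, N., Bengio, Y. (2008) Representational power of restricted Boltzmann machines and deep belief networks. \emph{Neural Comput.} 20.

\bibitem{MPSTV} M\'ezard, M., Parisi, G., Sourlas, N., Toulouse, G., Virasoro, M. (1984) Nature of the spin-glass phase. \emph{Phys. Rev. Lett.} 52.

\bibitem{NRS} Newman, C. M., Read, N., Stein, D. L. (2023) Proof of single-replica equivalence in short-range spin glasses. \emph{Phys. Rev. Lett.} 130. arXiv:2207.10208.

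\bibitem{NS97} Newman, C. M., Stein, D. L. (1997) Metastate approach to thermodynamic chaos. \emph{Phys. Rev. E} 55.

\bibitem{Pan13} Panchenko, D. (2013) The Parisi ultrametricity conjecture. \emph{Ann. of Math.} 177.

\bibitem{PanBook} Panchenko, D. (2013) \emph{The Sherrington-Kirkpatrick Model}. Springer.

\bibitem{Pan15} Panchenko, D. (2015) The free energy in a multi-species Sherrington-Kirkpatrick model. \emph{Ann. Probab.} 43.

\bibitem{Pitman} Pitman, J. (2006) \emph{Combinatorial Stochastic Processes}. Lecture Notes in Mathematics 1875. Springer.

\bibitem{Read} Read, N. Structural analysis of Gibbs states and metastates in short-range classical spin glasses: indecomposable metastates, dynamically-frozen states, and metasymmetry. arXiv:2406.13071.

\end{thebibliography}

\end{document}
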